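\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\sqrt{-1}\,}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Two-connected complex manifolds]{Two-connected compact complex
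manifolds with nonzero Euler number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 3$ we construct a 2-connected compact complex
manifold with $b_3=0$ and Euler number $(n-1)!$. These manifolds are
fibred in complex tori over the projective line, and the first of them
is a six-sphere.
\end{abstract}

\maketitle

\section*{Introduction}

A compact complex manifold with $b_2=0$ is never K\"ahler. The classical
examples are the Hopf manifolds and the products of odd spheres of Calabi
and Eckmann \cite{CE}. Their Euler number vanishes, and so does that of
every compact complex surface with $b_2=0$ (\cite{BHPV}, Chap.~VI).
Threefolds behave differently. Friedman \cite{Friedman} and Lu and Tian
\cite{LT} found complex structures on connected sums of copies of
$S^3\times S^3$, which have negative Euler number. Campana, Demailly and
Peternell asserted that a threefold with $b_2=0$ and nonzero Euler number
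carries no nonconstant meromorphic function \cite{CDP}. This was
disproved in 2026 by the complex structure on $S^6$ of Alp\"oge and
Claude \cite{Alpoge}, which is a fibration in 2-dimensional tori over
$\PP^1$; see Engel's account \cite{Engel}. Further complex structures on
the six-sphere and on rational homology six-spheres are given in
\cite{LR}, \cite{Viaclovsky}, \cite{Wang} and \cite{Yang}.

No sphere of higher dimension is almost complex. But one may ask in
which dimensions $n$ there are compact complex manifolds with $b_2=0$ and
nonzero Euler number, and whether they can be fibred over a curve. The
examples that we know from the literature are threefolds and their
products, so that $n$ is divisible by three. The complex structures on
products of $S^4$ with odd spheres found by Gao, Tang and Yan \cite{GTY}
again have Euler number zero.

We answer the question in all dimensions. Our main result,
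Theorem~\ref{main}, gives for each $n\geq 3$ a compact complex $n$-fold
$X$ with
$$
\pi_1(X)=\pi_2(X)=0,\qquad b_3(X)=0,\qquad e(X)=(n-1)!.
$$
Its algebraic reduction is a fibration $X\ra\PP^1$ in complex tori with
five singular fibres, all reduced and irreducible. Moreover, $X$ carries
a holomorphic $\CC^*$-action with exactly $(n-1)!$ fixed points. For
$n=3$ we recover the existence of a complex structure on $S^6$, so the
six-sphere is the first member of an infinite series.

The singular fibres are obtained by Mumford's toric construction
\cite{Mumford}. As in \cite{Alpoge}, a single totally degenerate fibre
accounts for the Euler number, and a logarithmic transformation kills the
class of the fibre. The two multiple fibres and the modular family of
\cite{Alpoge} have no counterpart here. Instead we arrange the singular
fibres in two clusters, in each of which the local monodromies commute
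and cancel. This cannot happen in a polarized family, but without a
polarization the periods of each cluster can be written down. To join
the clusters we attach twistor conics to the period map and smooth the
resulting curve. This device is taken from Viaclovsky \cite{Viaclovsky},
who used it to vary the complex structure on $S^6$.

\medskip
The paper has five sections. In the first we construct the singular
fibres and compute their cohomology in low degrees. The second deals with
period maps on $\PP^1$ and their gluing. The two clusters are introduced
in Section~3, and the invariants of the resulting monodromy group are
determined in Section~4. The last section contains the construction of
$X$ and the computation of its topology.

\section{Irreducible degenerations of complex tori}

Throughout we fix an integer $g\geq 2$ and put $\Lambda=\ZZ^{2g}$,
$V=\Lambda\otimes\RR$ and $V_\CC=\Lambda\otimes\CC$. For a field $k$ we
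write $V_k=\Lambda\otimes k$. We use the multivalued function
$$
\ell(t)=\frac{\log t}{2\pi\sqrt{-1}},\qquad
\Im\ell(t)=-\frac{\log|t|}{2\pi}.
$$

\begin{definition}
An endomorphism $N$ of $\Lambda$ is called \emph{elementary} of rank
$r\geq1$ if $N^2=0$ and $N\Lambda$ is a direct summand of $\Lambda$ of
rank $r$.
\end{definition}

For such $N$, each basis $a_1,\ldots,a_r$ of $N\Lambda$ extends to a
basis $a_i,b_i,c_j$ of $\Lambda$, with $1\leq i\leq r$ and
$1\leq j\leq 2g-2r$, such that $Nb_i=a_i$ and $Na_i=Nc_j=0$. We call
bases of this form \emph{adapted}. The real subspace
$(1+\ell(t)N)V\subset V_\CC$ is spanned by the $a_i$, the $c_j$ and the
$b_i+\I\Im\ell(t)\,a_i$. For $t\ra0$ it converges to
$$
V_N=(\ker N\otimes\RR)\oplus\I NV.
$$

Let $\Delta$ be a small disk around $0$, and let
$P:\Delta\ra\Hom(V_\CC,\CC^g)$ be a holomorphic map such that $P(0)$ is
injective on $V_N$. After shrinking $\Delta$ we obtain a family of
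complex tori
\begin{equation}\label{local family}
\CC^g/P(t)(1+\ell(t)N)\Lambda,\qquad t\in\Delta\setminus 0,
\end{equation}
with monodromy $1+N$. We complete it by the method of \cite{Mumford} and
\cite{AMRT}. Since no polarization is available, we give the argument.
For $g=2$ the unpolarized degenerations in question also occur in
\cite{SS}, Sections 4 and 5, as the case of degree zero.

\begin{proposition}\label{filling}
After shrinking $\Delta$, the family (\ref{local family}) extends to a
proper holomorphic map $Z\ra\Delta$ with $Z$ smooth, such that the
following holds:
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{enumerate}
\item The fibre $Z_0$ is reduced and irreducible, and its smooth locus
is isomorphic to $\CC^g/P(0)(\ker N)$.
\item The inclusion of a smooth fibre induces
$\pi_1(Z)=\Lambda/N\Lambda$.
\item The zero section extends over $\Delta$, and the translation by any
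holomorphic map $\Delta\ra\CC^g$ extends to $Z$.
\item The Euler number of $Z_0$ is $g!$ for $r=g$, and $0$ for $r<g$.
\end{enumerate}
\end{proposition}

\proof
Choose an adapted basis. Since $V_N$ contains the complex span of the
$a_i$, the vectors $P(0)a_i$ are linearly independent over $\CC$. After a
holomorphic change of frame we can assume that $P(t)a_i$ is the $i$-th
standard vector. Divide by $N\Lambda$ first, using $\exp(2\pi\I\cdot)$
in the first $r$ coordinates. Then $\lambda\in\Lambda/N\Lambda$ acts on
$(w,z,t)\in(\CC^*)^r\times\CC^{g-r}\times(\Delta\setminus0)$ by
$$
(w,z,t)\longmapsto
\big(t^{N\lambda}u_\lambda(t)\,w,\; z+p_\lambda(t),\; t\big).
$$
Here $N\lambda$ is regarded as an element of $\ZZ^r$, and
$u_\lambda:\Delta\ra(\CC^*)^r$ and $p_\lambda:\Delta\ra\CC^{g-r}$ are
holomorphic.

The hyperplanes $x_i\in\ZZ$ and $x_i-x_j\in\ZZ$ cut $\RR^r$ into
unimodular simplices, which fall into $r!$ classes modulo $\ZZ^r$. The
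cones over this triangulation of $\RR^r\times\{1\}$ define a smooth toric
variety, locally of finite type, with a function $t$. Let $W$ be the
preimage of $\Delta$. Each simplex of dimension $r$ gives a chart with
coordinates $\xi_0,\ldots,\xi_r$ in which $t=\xi_0\cdots\xi_r$. The
triangulation is periodic, so the above action extends to
$W\times\CC^{g-r}$.

We claim that it is properly discontinuous, with quotient proper over
$\Delta$. On the dense open set $t\neq0$ consider
$$
\varphi(w,z,t)=\Big(\frac{\log|w|}{\log|t|},\,z\Big)
\in\RR^r\times\CC^{g-r}.
$$
The barycentric coordinates of the first component with respect to a
simplex are the numbers $\log|\xi_i|/\log|t|$. They add up to $1$, and
they are bounded below where the $\xi_i$ are bounded. Hence $\varphi$ is
bounded on the trace of each compact set. Conversely, the first component
lies in the simplex only if all $|\xi_i|\leq1$. So over a closed subdisk
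each set on which $\varphi$ is bounded is relatively compact. Now
$\lambda$ translates $\varphi$ by the vector
$$
\varphi_t(\lambda)=
\Big(N\lambda+\frac{\log|u_\lambda(t)|}{\log|t|},\;p_\lambda(t)\Big).
$$
This is additive in $\lambda$ and converges to
$\varphi_0(\lambda)=(N\lambda,p_\lambda(0))$ for $t\ra 0$. The real
linear extension of $\varphi_0$ to $V/NV$ is bijective, because $P(0)$ is
injective on $V_N$. For small $\Delta$, the maps $\varphi_t$ and their
inverses are therefore uniformly bounded. It follows that a relatively
compact open set meets only finitely many of its translates. The group is
torsion free, so the action is also free, and the quotient $Z$ is a
manifold. Moreover, each orbit with $t\neq0$ meets a fixed set on which
$\varphi$ is bounded. Thus the preimage in $Z$ of a closed subdisk
contains a dense relatively compact set, and is compact.

The components of $t=0$ in $W$ correspond to the vertices of the
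triangulation. They are permuted transitively, with stabilizer
$\ker N/N\Lambda$. This gives (i). The space $W$ is simply connected,
since the rays of the fan span $\ZZ^{r+1}$, and (ii) follows. The zero
section is $w=1$, $z=0$, and it extends in the chart of the vertex $0$.
Translations extend by means of the torus action on $W$. Finally, $Z_0$
has one stratum for each class of simplices. For a simplex of dimension
$d$ it is the connected commutative Lie group
$((\CC^*)^{r-d}\times\CC^{g-r})/\ZZ^{2g-2r}$. Its Euler number is zero
unless $d=r=g$, whence (iv).
\qed

\medskip
To compute the cohomology of $Z$ we need some linear algebra.

\begin{lemma}\label{local invariants}
The invariants of $1+N$ in $\ext^2V_\QQ$, and likewise in
$\ext^2V_\QQ^*$, have codimension $r(2g-r-1)$. The invariants in
$\ext^{2g-2}V_\QQ^*$ are spanned by products of invariant forms of
degree one and two.
\end{lemma}

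\proof
Write $V_\QQ=A\oplus B\oplus C$ according to an adapted basis. The
invariants are the kernel of $N$, acting as a derivation. It maps
$\ext^2B$ injectively to $A\otimes B$ and $B\otimes C$ injectively to
$A\otimes C$. It maps $A\otimes B$ onto $\ext^2A$, with kernel spanned by
the $Nb\wedge b$ for $b\in B$, and it vanishes on $\ext^2(A\oplus C)$. So
its rank is $2\binom r2+r(2g-2r)=r(2g-r-1)$.

We also see that the invariants are spanned by bivectors of the forms
$a_i\wedge a_j$, $a_i\wedge c_j$, $c_i\wedge c_j$ and $a_i\wedge b_i$,
taken from various rational adapted bases. Let
$\alpha_i,\beta_i,\gamma_j$ be the dual basis. Under the isomorphism
$\ext^2V_\QQ\simeq\ext^{2g-2}V_\QQ^*$ such a bivector becomes the product
of the remaining $2g-2$ dual vectors. In this product each $\alpha_i$
is accompanied by $\beta_i$. The forms $\beta_i$, $\gamma_j$ and
$\alpha_i\wedge\beta_i$ are invariant.
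\qed

\begin{proposition}\label{local cohomology}
Let $F\subset Z$ be a smooth fibre and $k$ a field. For $q\leq2$,
restriction maps $H^q(Z,k)$ bijectively onto the monodromy invariants in
$H^q(F,k)$. The map $H^3(Z,\QQ)\ra H^3(F,\QQ)$ is injective.
\end{proposition}

\proof
For $q\leq 1$ use Proposition~\ref{filling} (ii). The singular locus of
$Z_0$ has complex codimension two in $Z$, so cohomology with support in
it vanishes in degrees $\leq3$. By the Thom isomorphism $H^2_{Z_0}(Z)=k$,
and $H^3_{Z_0}(Z)$ injects into $H^1$ of the smooth locus of $Z_0$. Hence
$$
\dim H^3_{Z_0}(Z)\leq 2g-r.
$$
Let $M\subset Z$ be the preimage of a circle around $0$. It is a
deformation retract of $Z\setminus Z_0$. The divisor $Z_0$ is principal,
so we get an exact sequence
$$
0\lra H^2(Z)\lra H^2(M)\lra H^3_{Z_0}(Z)\lra H^3(Z)\lra H^3(M).
$$
We also have the Wang sequences
$$
0\lra H^{q-1}(F)_{\mathrm{coinv}}\stackrel{\iota}{\lra}H^q(M)\lra
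H^q(F)^{\mathrm{inv}}\lra0,
$$
where $\iota$ is the Gysin map of $F\subset M$.

Take $q=2$. The term on the left is the dual of $\ker N\otimes k$ and has
dimension $2g-r$. For $v\in\ker N$, the translations by the real
multiples of $P(t)v$ define a circle action on $Z$. Sweeping out the zero
section in $M$ we obtain a 2-torus, on which $\iota(\xi)$ takes the value
$\pm\xi(v)$. This torus bounds in $Z$, because the zero section extends.
Consequently the image of $\iota$ meets $H^2(Z)$ trivially. So it injects
into $H^3_{Z_0}(Z)$, and by the dimension bound it maps onto this space.
We infer that $H^2(Z)\ra H^2(F)^{\mathrm{inv}}$ is bijective and that
$H^3(Z)\ra H^3(M)$ is injective.

Now let $k=\QQ$, and suppose that $\theta\in H^3(Z)$ vanishes on $F$.
Write $\theta|_M=\iota(\lambda)$ with $\lambda\in H^2(F)$. By
Lemma~\ref{local invariants} and what we have just shown, each invariant
class $\zeta\in H^{2g-2}(F)$ extends to $Z$. Since $M$ bounds,
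$$
0=\int_M\theta\cup\zeta=\pm\int_F\lambda\cup\zeta.
$$
By Poincar\'e duality $\lambda$ is zero in the coinvariants. Hence
$\theta|_M=0$ and $\theta=0$.
\qed

\section{Period maps on the projective line}

We describe families of tori over $\PP^1$ by two pieces of data, one for
the monodromy and one for the complex structure.

\begin{definition}
A \emph{lattice family} with finite singular set $\Sigma\subset\PP^1$ is
a multivalued holomorphic map $Y:\PP^1\setminus\Sigma\ra\GL(V_\CC)$ whose
branches differ by right multiplication with elements of $\GL(\Lambda)$,
and which near each $p\in\Sigma$ has a branch of the form
$$
H(t)(1+\ell(t)N_p).
$$
Here $t$ is a local coordinate at $p$, the matrix $H$ is holomorphic and
invertible at $p$, and $N_p$ is elementary.
\end{definition}

The real subspace $R_Y(t)=Y(t)V\subset V_\CC$ does not depend on the
branch. Setting $R_Y(p)=H(p)V_{N_p}$, we obtain a \emph{continuous} map
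from $\PP^1$ to the Grassmannian of real $2g$-dimensional subspaces of
$V_\CC$. Let $\Gr$ be the Grassmannian of complex $g$-dimensional
subspaces of $V_\CC$. A \emph{period map} for $Y$ is a morphism
$K:\PP^1\ra\Gr$ with
$$
K(t)\cap R_Y(t)=0\qquad\text{for all } t\in\PP^1.
$$
By compactness, this condition is preserved under uniformly small
perturbations of $K$ and $R_Y$. A period map defines a family of tori
$V_\CC/(K(t)+Y(t)\Lambda)$ over $\PP^1\setminus\Sigma$.
Proposition~\ref{filling} completes it to a compact complex manifold of
dimension $g+1$, fibred over $\PP^1$ with a section.

Let $D\subset\Gr$ be the open set of all $K$ with $K\cap V=0$. Through
$V\simeq V_\CC/K$ it is the space of complex structures on $V$. It has
two components, one for each orientation, and both are homogeneous under
$\GL^+(V)$. For $V=\CC^2$ consider the real linear maps
\begin{equation}\label{twistor}
P_s(z_1,z_2)=(z_1+s\bar z_2,\;z_2-s\bar z_1),\qquad s\in\CC.
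\end{equation}
They satisfy $|P_s(z)|^2=(1+|s|^2)|z|^2$. The kernels of their complex
linear extensions to $V_\CC$, together with the limit for $s\ra\infty$,
form a rational curve in $D$. This is the \emph{twistor conic}, which
goes back to Blanchard \cite{Blanchard}. The next lemma is a simple
variant of the connectivity theorem of Buskin and Izadi \cite{BI}.

\begin{lemma}\label{chains}
Any two points in a component of $D$ are joined by a chain of complete
rational curves contained in $D$.
\end{lemma}

\proof
Fix $K\in D$ and use it to identify $V$ with $\CC^g$. The $h\in\GL^+(V)$
for which $hK$ is joined to $K$ form a subgroup. It contains the
stabilizer $\GL_g(\CC)$. Put $J(z)=(\bar z_2,-\bar z_1,0,\ldots,0)$. The
points $\exp(\theta J)K$, $\theta\in\RR$, lie on the twistor conic in the
first two coordinates. So the subgroup contains all $\exp(\theta J)$, and
it suffices to see that $\mathfrak{gl}_g(\CC)$ and $J$ generate the Lie
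algebra $\mathfrak{gl}(V)$.

An element $X\in\mathfrak{gl}_g(\CC)$ acts on the antilinear maps
$z\mapsto M\bar z$ by $M\mapsto XM-M\bar X$. Taking $X=\I$ shows that
each real submodule is a complex subspace. Comparing $X$ with $\I X$
then shows that it is stable under left and right multiplication by
arbitrary matrices. Hence $J$ generates the module of all antilinear
maps.
\qed

\begin{proposition}\label{density}
Let $Y$ be a lattice family with $0\notin\Sigma$ and $R_Y(0)=V$. Suppose
$Y$ has a period map whose value at $0$ lies in the component $D^+$ of
$D$. Then the values at $0$ of the period maps for $Y$ are dense in
$D^+$.
\end{proposition}

\proof
Let $E\subset D^+$ be the set of these values, and $\bar E$ its closure
in $D^+$. Suppose $K$ is a period map with $K(0)\in D^+$, and
$\gamma:\PP^1\ra D^+$ is a morphism with $\gamma(\infty)=K(0)$. We claim
that $\gamma(0)\in\bar E$.

Let $S$ be the blowing-up of $\PP^1\times\CC$ at $(0,0)$, viewed as a
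family of curves $S_\varepsilon$ with $\varepsilon\in\CC$. The fibre
$S_0$ consists of $\PP^1$ and the exceptional curve, on which
$t/\varepsilon$ is a coordinate. The maps $K$ and $\gamma$ define a
morphism $\phi_0:S_0\ra\Gr$. The tangent bundle of $\Gr$ is globally
generated and $H^1(S_0,\mathcal O)=0$, so $H^1(S_0,\phi_0^*T_{\Gr})=0$.
Therefore the relative space of morphisms is smooth over $\CC$ at
$\phi_0$ (\cite{Kollar}, I.2.17 and II.1.7), and $\phi_0$ extends to a
holomorphic map $\phi$ on a neighbourhood of $S_0$. Pull $R_Y$ back to
$S$. It is constant with value $V$ on the exceptional curve. So
$\phi\cap R_Y=0$ holds along $S_0$, hence along $S_\varepsilon$ for small
$\varepsilon$. The restrictions of $\phi$ to these $S_\varepsilon$ are
period maps, and their values at $0$ converge to $\gamma(0)$. This proves
the claim.

Thus each rational curve in $D^+$ that meets $E$ lies in $\bar E$. If a
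rational curve meets $\bar E$, it has translates by elements of
$\GL^+(V)$ arbitrarily close to $1$ that meet $E$. So it lies in $\bar E$
as well. Now Lemma~\ref{chains} gives $\bar E=D^+$.
\qed

\medskip
We can now join two lattice families.

\begin{proposition}\label{gluing}
Let $Y_1$ be a lattice family that is nonsingular at $\infty$, with a
branch satisfying $Y_1(\infty)=1$. Let $Y_2$ be a lattice family that is
nonsingular on $|t|<2$, with a branch satisfying $Y_2(0)=1$. Suppose
$Y_1$ has a constant period map $K_1$, and $Y_2$ has a period map whose
value at $0$ lies in the same component of $D$ as $K_1$. Then for small
$\varepsilon>0$ there is a lattice family $Y$ admitting a period map,
such that
$$
Y(t)=H_+(t)\,Y_1(t/\varepsilon)\ \text{ for }|t|<\tfrac32,\qquad
Y(t)=H_-(t)\,Y_2(t)\ \text{ for }\tfrac12<|t|\leq\infty.
$$
Here $H_\pm$ are single-valued, holomorphic and invertible, and on the
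common annulus the two formulas agree for the given branches.
\end{proposition}

\proof
The set $U\subset\Gr$ of constant period maps for $Y_1$ is an open
neighbourhood of $K_1$. By Proposition~\ref{density} there is a period
map $K$ for $Y_2$ with $K(0)\in U$. Choose $0<\delta<1$ such that
$Y_2(t)^{-1}K(t)\in U$ for $|t|\leq\delta$.

On the annulus, $G_\varepsilon(t)=Y_2(t)Y_1(t/\varepsilon)Y_2(t)^{-1}$
converges uniformly to $1$ for $\varepsilon\ra0$. By the Laurent
decomposition, each bounded holomorphic matrix on the annulus is a sum
of bounded holomorphic matrices on the two disks. So the implicit
function theorem yields a Birkhoff factorization
$G_\varepsilon=A_+^{-1}A_-$, with $A_+$ holomorphic on $|t|<3/2$ and
$A_-$ holomorphic on $1/2<|t|\leq\infty$, both converging uniformly to
$1$. Put $H_+=A_+Y_2$ and $H_-=A_-$. The two formulas then agree on the
annulus and define a lattice family $Y$.

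We check that $K$ is a period map for $Y$ if $\varepsilon$ is small. For
$|t|\leq\delta$ we have $H_+(t)^{-1}K(t)\in U$, so $K(t)$ meets
$R_Y(t)=H_+(t)R_{Y_1}(t/\varepsilon)$ trivially. For $|t|\geq\delta$ the
map $R_Y$ converges uniformly to $R_{Y_2}$.
\qed

\section{Two clusters of singular fibres}

From now on $a_1,\ldots,a_g,b_1,\ldots,b_g$ is a fixed basis of
$\Lambda$, with dual basis $\alpha_i,\beta_i$. Define endomorphisms
$$
N_1=\sum_{i<g}a_i\otimes\beta_i,\qquad N_2=a_g\otimes\beta_g,\qquad
N_3=\sum_{i<g}(b_i-b_{i+1})\otimes(\alpha_i-\alpha_{i+1}),
$$
and $N_0=N_1+N_2$. They are elementary. The ranks of $N_0,N_1,N_2,N_3$
are $g$, $g-1$, $1$ and $g-1$, respectively.

The first cluster is
$$
Y_1(s)=1+\ell\Big(\frac s{s-2}\Big)N_1+\ell\Big(\frac s{s-3}\Big)N_2.
$$
Since $N_1N_2=N_2N_1=0$, this is a lattice family. Its singular points
are $0,2,3$, with endomorphisms $N_0,-N_1,-N_2$. The principal branch
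satisfies $Y_1(\infty)=1$.

\begin{proposition}\label{first cluster}
The lattice family $Y_1$ has a constant period map.
\end{proposition}

\proof
The imaginary parts of the two logarithmic coefficients are
$$
y_1(s)=\frac1{2\pi}\log\Big|1-\frac2s\Big|\qquad\text{and}\qquad
y_2(s)=\frac1{2\pi}\log\Big|1-\frac3s\Big|.
$$
Note that $y_1(3)$ and $y_2(2)$ lie in the open interval $(-1,0)$. Put
$\kappa=0$ for even $g$ and $\kappa=1$ for odd $g$. Then the function
$$
h=(y_2+\kappa)(y_1^{g-1}-\kappa)
$$
tends to $+\infty$ at each of the points $0,2,3$. Indeed, at $0$ both
factors tend to $+\infty$. At $2$ the first factor has a nonzero limit
of sign $(-1)^{g-1}$, and the second tends to infinity with the same
sign. At $3$ the first factor tends to $-\infty$, and the second has a
negative limit. So there is a real number $m$ with $h+m>0$ on
$\PP^1\setminus\{0,2,3\}$.

Let $C$ be the real $g\times g$ matrix with entries
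$$
C_{i,i+1}=1\ \ (i<g),\qquad C_{g-1,1}=C_{g,g}=\kappa,\qquad
C_{g,1}=(-1)^{g-1}m,
$$
and zeros elsewhere. The upper left minor of size $g-1$ in
$C+\diag(y_1,\ldots,y_1,y_2)$ equals $y_1^{g-1}-\kappa$. The only
permutation that moves $g$ and contributes to the determinant is the
full cycle. Hence
\begin{equation}\label{determinant}
\det\big(C+\diag(y_1,\ldots,y_1,y_2)\big)=h+m>0.
\end{equation}
Define $P:V_\CC\ra\CC^g$ by sending $a_j$ to the $j$-th standard vector
and $b_j$ to the $j$-th column of $\I C$. We have to show that $P$ is
injective on each $R_{Y_1}(s)$. Since the $a_j$ map to a basis of
$\RR^g$, this is a condition on imaginary parts. For $s\neq0,2,3$ it is
(\ref{determinant}). For $s=0$ the space $R_{Y_1}(s)$ is the complex span
of the $a_j$, and the condition is obvious. For $s=2$ it is spanned by
all $a_j$, the $\I a_j$ with $j<g$, and $b_g+\I y_2(2)a_g$. The condition
reads $\kappa+y_2(2)\neq0$. For $s=3$ it is spanned by all $a_j$, by
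$\I a_g$, and the $b_j+\I y_1(3)a_j$ with $j<g$. The condition reads
$y_1(3)^{g-1}-\kappa\neq0$. Both hold, so $\ker P$ is a constant period
map.
\qed

\medskip
The second cluster is
$$
Y_2(t)=1+\ell(s)N_3,\qquad s=\frac{2-t}{2+t}.
$$
Its singular points are $t=2$ and $t=-2$, with endomorphisms $N_3$ and
$-N_3$. The principal branch satisfies $Y_2(0)=1$.

\begin{proposition}\label{second cluster}
For each component of $D$, the lattice family $Y_2$ has a period map
whose value at $0$ lies in this component.
\end{proposition}

\proof
Put $y=\Im\ell(s)$. The map $R_{Y_2}$ depends only on the real
endomorphism $N_3$, so we can treat invariant summands of $V$ separately.
Since $N_3$ has rank $g-1$, the space $V$ is a sum of 4-dimensional
summands on which $N_3$ has rank two, and one further summand. For odd
$g$ the latter is a plane on which $N_3$ vanishes. For even $g$ it is
4-dimensional, and $N_3$ has rank one on it.

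On the plane take any constant complex structure. On a summand of rank
two choose an adapted basis and define $P$ as in the preceding proof,
with $C$ the rotation by a right angle. The relevant determinant is
$y^2+1$, and the condition at $s=0,\infty$ is obvious.

Identify the summand of rank one with $\CC^2$ in such a way that
$N_3(z)=(\Im z_1)\,d$, where $d=(1,0)$. Here we use the twistor conic
(\ref{twistor}), with the same parameter $s$. Let $I_s$ be the
corresponding complex structure. Solving $P_s(z)=\I P_s(d)$ gives
$$
N_3(I_sd)=\rho(s)\,d,\qquad \rho(s)=\frac{1-|s|^2}{1+|s|^2}.
$$
For $s\neq0,\infty$ and real $v$ we have
$P_s(v+\I yN_3v)=P_s(v+yI_sN_3v)$, and
$$
\det(1+yI_sN_3)=1+y\rho(s)\geq1,
$$
because $y$ and $\rho$ have the same sign. For $s=0,\infty$ the condition
is $I_sd\notin\ker N_3\otimes\RR$, which holds since $\rho=\pm1$.

The direct sum of these maps is a period map for $Y_2$. An adapted basis
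for $N_3$ contains two vectors $c_j$. Changing the sign of one of them
commutes with $N_3$ and reverses the orientation of $V$. This yields a
period map for the other component.
\qed

\section{The monodromy group}

Let $\Gamma\subset\GL(\Lambda)$ be generated by $1+N_1$, $1+N_2$ and
$1+N_3$. It also contains $1+N_0$. Put
$$
u=\sum a_i,\qquad x=\sum\beta_i,\qquad\omega=\sum\alpha_i\wedge\beta_i.
$$
These are $\Gamma$-invariant, and $x=\omega(u,\cdot)$. We have
\begin{equation}\label{splitting}
\Lambda=N_0\Lambda\oplus N_3\Lambda\oplus\ZZ b_1,\qquad
N_0\Lambda\oplus N_3\Lambda=\ker x.
\end{equation}
Write $N_3a_i=\sum_jL_{ij}b_j$. The matrix $L$ is symmetric and
tridiagonal, with entries $-1$ next to the diagonal. So over any field
the last standard vector is cyclic for $L$.

\begin{proposition}\label{invariants}
For each field $k$, the spaces of $\Gamma$-invariants in $V_k$, $V_k^*$
and $\ext^2V_k^*$ are spanned by $u$, $x$ and $\omega$, respectively.
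\end{proposition}

\proof
An invariant vector lies in the kernels of $N_0$ and $N_3$, so it is a
multiple of $u$. An invariant linear form vanishes on their images, so
it is a multiple of $x$.

Suppose an alternating form $\eta$ is invariant under $1+N$, with
$N^2=0$. Then $\eta(Nv,w)=0$ whenever $Nw=0$. In particular
$\eta(Nv,Nw)=0$, and therefore $\eta(Nv,w)=-\eta(v,Nw)$ for all $v,w$.
Now let $\eta$ be $\Gamma$-invariant. From $N_0$ we get
$\eta(a_i,a_j)=0$. From $N_3$ we get $\eta(b_i-b_{i+1},b_j)=0$, hence
$\eta(b_i,b_j)=\eta(b_j,b_j)=0$. Put $M_{ij}=\eta(a_i,b_j)$. The
relations for $N_0$, $N_2$ and $N_3$ show in turn that $M$ is symmetric,
that $M_{gj}=0$ for $j<g$, and that $ML=LM$. So $M$ commutes with $L$ and
has a cyclic vector of $L$ as an eigenvector. Hence $M$ is scalar.
\qed

\medskip
The next proof follows the familiar argument of Kazhdan and Margulis on
symplectic transvections (compare \cite{Deligne}, 5.10 and 5.11).

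\begin{proposition}\label{three-forms}
The space of $\Gamma$-invariants in $\ext^3V_\QQ^*$ is spanned by
$x\wedge\omega$.
\end{proposition}

\proof
We work over $\CC$. Let $\eta$ be an invariant 3-form, $G$ the identity
component of its stabilizer in the symplectic group of $\omega$, and
$\mathfrak g$ the Lie algebra of $G$. It contains all $N_i$. Put
$\tau_v=v\otimes\omega(v,\cdot)$, and let $Q\subset V_\CC$ be the set of
all $v$ with $\tau_v\in\mathfrak g$. This is a $G$-stable Zariski closed
cone. It contains $a_g$, since $N_2=\tau_{a_g}$. If $v,w\in Q$ satisfy
$\omega(v,w)\neq0$, then $Q$ contains $\exp(\CC\tau_v)w=w+\CC v$, and
hence the plane spanned by $v$ and $w$.

The orbit $O=Ga_g$ is irreducible. Its span is stable under the $N_i$,
so it contains the vectors $(N_0N_3)^ja_g$, hence all $a_i$, hence
$\ker x$ by (\ref{splitting}). As $g\geq2$, the form $\omega$ does not
vanish identically on $O\times O$. Let $O_j$ be the Zariski closure of
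the set of linear combinations of $j$ vectors from $O$. It is irreducible
and contains $O$, so $\omega\neq0$ on a dense subset of $O_j\times O$. By
induction all $O_j$ lie in $Q$. Consequently $\ker x\subset Q$.

Let $U\subset\ker x$ be the orthogonal complement of the hyperbolic plane
spanned by $u$ and $b_1$. Write $\omega=\omega_U+x'\wedge x$, where
$x',x$ is the basis dual to $u,b_1$. The $\tau_v$ with $v\in U$ span
$\mathfrak{sp}(U)$, so $\eta$ is invariant under $\operatorname{Sp}(U)$.
This group contains $-1$, and its invariant 2-forms on $U$ are the
multiples of $\omega_U$. Hence $\eta=(px+qx')\wedge\omega_U$ with
$p,q\in\CC$. Since $\tau_u$ annihilates $\eta$, we have $q=0$.
\qed

\section{The manifolds and their topology}

Let $n=g+1$. By Propositions~\ref{first cluster} and
\ref{second cluster}, we can apply Proposition~\ref{gluing} to $Y_1$ and
$Y_2$. Take $\varepsilon<1/6$. We obtain a lattice family $Y$ with a
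period map $K$. Its singular points, endomorphisms and ranks are as
follows:
$$
\begin{array}{c|ccccc}
p & 0 & 2\varepsilon & 3\varepsilon & 2 & -2\\ \hline
N_p & N_0 & -N_1 & -N_2 & N_3 & -N_3\\
r_p & g & g-1 & 1 & g-1 & g-1
\end{array}
$$
Complete the family of tori by Proposition~\ref{filling}. At $p=0$ we use
a basis of $N_0\Lambda$ in which the primitive vector $u$ has the
coordinates $(1,2,\ldots,g)$. This choice matters only for
Proposition~\ref{action}.

Let $X_+$ and $X_-$ be the parts of the completed family over $|t|<3/2$
and over $1/2<|t|\leq\infty$. On the common annulus $Y$ has a
distinguished single-valued branch. The vector $\ell(t)Y(t)b_1$ is well
defined modulo $Y(t)\Lambda$, so it gives a holomorphic section of the
family over the annulus. Glue $X_+$ to $X_-$ by the translation with this
section; this is a logarithmic transformation of multiplicity one in the
sense of Kodaira. The result is a compact complex $n$-fold with a
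fibration
$$
f:X\lra\PP^1,
$$
whose monodromy group is $\Gamma$.

Let $F$ be the fibre over $t=1$. The preimage $M$ of the unit circle is a
real torus. The zero sections of $X_+$ and $X_-$ cut out two loops
$\sigma_+,\sigma_-\subset M$. Each of them bounds a disk in $X$. By
construction,
\begin{equation}\label{twist}
\pi_1(M)=\Lambda\oplus\ZZ\sigma_+\qquad\text{and}\qquad
\sigma_-=\sigma_+\pm b_1.
\end{equation}

\begin{proposition}\label{simply connected}
The manifold $X$ is simply connected.
\end{proposition}

\proof
The fundamental group of the complement of the singular fibres in
$X_\pm$ maps onto $\pi_1(X_\pm)$. It is generated by $\pi_1(F)=\Lambda$
and by loops in the zero section, and the latter are contractible in
$X_\pm$. By van Kampen's Theorem, $\Lambda\ra\pi_1(X)$ is surjective. Its
kernel contains $N_0\Lambda$ and $N_3\Lambda$ by
Proposition~\ref{filling} (ii), and it contains $b_1$ by (\ref{twist}).
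Now use (\ref{splitting}).
\qed

\begin{proposition}\label{action}
The translations by complex multiples of $Y(t)u$ define a holomorphic
$\CC^*$-action on $X$ with exactly $g!$ fixed points.
\end{proposition}

\proof
All $N_p$ annihilate $u$, so $Y(t)u$ is single-valued and holomorphic on
$\PP^1$. The translations extend over the singular fibres and commute
with the gluing. Integral multiples act trivially, so we get an action of
$\CC/\ZZ=\CC^*$. It has no fixed points in smooth fibres. For $p\neq0$ we
have $u\notin N_pV$. In the notation of the proof of
Proposition~\ref{filling} this gives $p_u(0)\neq0$, so the generating
vector field has no zeros on the fibre over $p$.

Near the fibre over $0$, the action comes from the one-parameter subgroup
$u$ of the torus acting on $W$. Its vector field vanishes precisely on
the orbits of those simplices to which $u$ is parallel. The vector
$(1,2,\ldots,g)$ is parallel to none of the hyperplanes $x_i=0$ and
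$x_i=x_j$. So only the $g!$ classes of simplices of dimension $g$
contribute.
\qed

\medskip
We turn to the Leray spectral sequence
$E_2^{p,q}=H^p(\PP^1,R^qf_*k)$, with $k$ a field. Let $j$ be the
inclusion of $\PP^1\setminus\Sigma$, and regard $\Gamma$-modules as local
systems on this set. According to Proposition~\ref{local cohomology},
$$
R^qf_*k=j_*\ext^qV_k^*\qquad\text{for } q\leq2.
$$
Recall that for a local system $E$, the groups $H^0(\PP^1,j_*E)$ and
$H^2(\PP^1,j_*E)$ are the invariants and the coinvariants, and that
\begin{equation}\label{euler}
\chi(\PP^1,j_*E)=2\dim E-\sum_{p\in\Sigma}\operatorname{codim}E_p,
\end{equation}
where $E_p\subset E$ is the space of invariants of the local monodromy.

\begin{proposition}\label{second homology}
We have $H_2(X,\ZZ)=0$.
\end{proposition}

\proof
It suffices to show $H^2(X,k)=0$ for each field $k$. By
Proposition~\ref{invariants}, the spaces $E_2^{0,1}=kx$ and $E_2^{2,1}$
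are 1-dimensional. The ranks $r_p$ add up to $4g-2$, so (\ref{euler})
gives $\chi(j_*V_k^*)=2$. Hence $E_2^{1,1}=0$. Since $H^1(X,k)=0$, the
differential $d_2:E_2^{0,1}\ra E_2^{2,0}=k$ is injective, and therefore
bijective. It follows that $H^2(X,k)$ injects into $E_2^{0,2}=k\omega$.

Suppose $\theta\in H^2(X,k)$ restricts to $c\omega$ on $F$. Let the unit
circle in $\CC^*$ act on the disks bounded by $\sigma_+$ and $\sigma_-$.
This shows that the classes $\sigma_+\wedge u$ and $\sigma_-\wedge u$ in
$H_2(M,\ZZ)$ vanish in $X$. By (\ref{twist}), so does $u\wedge b_1$. Thus
$c=c\omega(u,b_1)=0$, and $\theta=0$.
\qed

\begin{proposition}\label{third homology}
We have $b_3(X)=0$.
\end{proposition}

\proof
Take $k=\QQ$. Since $H^2(X,\QQ)=0$, the differential
$d_2:E_2^{0,2}\ra E_2^{2,1}$ is injective. Both spaces are 1-dimensional,
so $E_3^{2,1}=0$.

Next consider $\ext^2V_\QQ^*$. It is self-dual by means of $\omega$, so
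$E_2^{0,2}$ and $E_2^{2,2}$ are both 1-dimensional. By
Lemma~\ref{local invariants} and (\ref{euler}),
$$
\chi(j_*\ext^2V_\QQ^*)=2g(2g-1)-\big(g(g-1)+3g(g-1)+(2g-2)\big)=2.
$$
Hence $E_2^{1,2}=0$.

By Proposition~\ref{local cohomology}, the space $E_2^{0,3}$ injects into
$H^3(F,\QQ)$. By Proposition~\ref{three-forms} it is spanned by the
product $x\omega$. It remains to see that $d_2(x\omega)\neq0$. Let
$h=d_2x$, which generates $E_2^{2,0}$. We have $x\omega^g=0$, since the
fibres have real dimension $2g$. As $d_2$ is a derivation, this gives
$$
h\omega^g=g\,x\,\omega^{g-1}d_2\omega .
$$
Consequently
$$
\omega^{g-1}d_2(x\omega)=h\omega^g-x\,\omega^{g-1}d_2\omega
=\frac{g-1}{g}\,h\omega^g.
$$
The map $\QQ\ra R^{2g}f_*\QQ$ defined by $\omega^g$ is an isomorphism
outside $\Sigma$, so it is bijective on $H^2$. Thus $h\omega^g\neq0$.
\qed

\medskip
Summing up:

\begin{theorem}\label{main}
For each $n\geq3$ there is a compact connected complex manifold $X$ of
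dimension $n$ with the following properties:
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{enumerate}
\item $\pi_1(X)=\pi_2(X)=0$ and $b_3(X)=0$.
\item The Euler number of $X$ is $(n-1)!$.
\item $X$ has algebraic dimension one. Its algebraic reduction is a
holomorphic map $X\ra\PP^1$ whose smooth fibres are complex tori. It has
five singular fibres, all reduced and irreducible.
\item $X$ has a holomorphic $\CC^*$-action with exactly $(n-1)!$ fixed
points.
\end{enumerate}
\end{theorem}

\proof
Assertion (i) follows from Propositions~\ref{simply connected},
\ref{second homology} and \ref{third homology}, together with the
Hurewicz Theorem. The Euler number of $X$ is the sum of those of the
singular fibres, so (ii) follows from Proposition~\ref{filling} (iv).
Assertion (iv) is Proposition~\ref{action}.

As to (iii), a prime divisor dominating $\PP^1$ would cut out a nonzero
effective divisor on a smooth fibre. This fibre is K\"ahler, so the class
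of the divisor would be nonzero, contradicting $b_2(X)=0$. Hence a
meromorphic function on $X$ has no poles on a general fibre. It is
constant there, so it comes from $\PP^1$.
\qed

\begin{corollary}
A compact connected complex manifold of dimension $n\geq1$ with $b_2=0$
and nonzero Euler number exists if and only if $n\geq3$. It can be chosen
2-connected, with any prescribed algebraic dimension $a$ in the range
$1\leq a\leq n/3$.
\end{corollary}

\proof
Curves have $b_2=1$. Surfaces with $b_2=0$ have $b_1=1$ by the
Enriques--Kodaira classification, hence Euler number zero. For the
existence, write $n$ as a sum of $a$ integers $\geq3$ and take the
product of the corresponding manifolds from Theorem~\ref{main}. It is
fibred in tori over $(\PP^1)^a$. As above, all its meromorphic functions
come from the base.
\qed

\begin{remark}
For $n=3$, Poincar\'e duality shows that $X$ is a homotopy sphere, so it
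is diffeomorphic to $S^6$. The fibration has no multiple fibres, and the
$\CC^*$-action has just two fixed points. For $n\geq4$ we have not
determined the torsion group $H_3(X,\ZZ)$ or the diffeomorphism type of
$X$. We do not know whether compact complex manifolds with nonzero Euler
number can be arbitrarily highly connected.
\end{remark}

\end{document}
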